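\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\def\H{{\mathbb{H}}}
\def\R{{\mathbb{R}}}
\def\g{{\bf g}}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Supercritical defocusing NLS]{Global regularity for logarithmically supercritical Schr\"odinger equations in curved spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove large-data global regularity for the energy-supercritical equation
\[
(i\partial_t+\Delta_\g)u=u|u|^4\log^a(2+|u|^2),\qquad 0\le a<a_0,
\]
on every three-manifold of bounded geometry that satisfies the short-time dispersive estimate. Neither the data nor the manifold need have any symmetry, and the manifold need not carry a Morawetz inequality. For $a=0$ we obtain global well-posedness in $H^1$, with a single-exponential bound. On the hyperbolic space $\H^3$ all these solutions scatter.

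The proof uses neither concentration compactness nor the Euclidean theorem. It rests on a local Morawetz inequality whose weight solves a Monge--Amp\`ere equation.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Our aim is to carry the large-data theory of defocusing Schr\"odinger equations on Riemannian manifolds past the energy-critical threshold. We study
\begin{equation}\label{NLS}
(i\partial_t+\Delta_\g)u=u|u|^4\log^a(2+|u|^2),\qquad u(0)=\phi,
\end{equation}
on a complete three-manifold $(M,\g)$ without boundary. We assume \emph{bounded geometry}: the injectivity radius is positive, and the curvature tensor and each of its covariant derivatives are bounded. Solutions conserve mass and energy, and these control the $H^1$ norm. The equation is energy-critical if $a=0$ and energy-supercritical if $a>0$.

The critical problem in $\R^3$ was solved by Bourgain \cite{B} for radial data and by Colliander--Keel--Staffilani--Takaoka--Tao \cite{CKSTT} in general. Ionescu--Pausader--Staffilani \cite{IPS} solved it in $\H^3$, by the method of Kenig--Merle \cite{KM}. Their proof has four ingredients: a dispersive estimate, a global Morawetz inequality, the theorem of \cite{CKSTT}, and uniform control of the geometry at infinity. They suggested that it should extend to other manifolds. Several further geometries have since been treated by reduction to the Euclidean theorem; see for example \cite{IP,PTW,KVZ,J,ZZZ}. These compactness arguments give no explicit bounds, and they do not allow the nonlinearity to be stronger than critical.

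We show that the first and the last ingredient suffice for global regularity, and that they suffice beyond the critical case. Our hypothesis on the linear flow is the following. For some $\delta\in(0,1/2]$ and $T_0\in\{1,\infty\}$,
\begin{equation}\label{D}
\int_\tau^{T_0}\big\|e^{(it+N^{-2})\Delta_\g}\big\|_{L^1\to L^\infty}\,dt\lesssim N(N^2\tau)^{-\delta},\qquad N\ge1,\quad N^{-2}\le\tau\le T_0 .
\end{equation}
This holds with $\delta=1/2$ if $\|e^{it\Delta_\g}\|_{L^1\to L^\infty}\lesssim t^{-3/2}$ for $0<t<T_0$. It also tolerates a loss of a factor $N^s$, $s<1/2$, at times $t\ge 1/N$.

\begin{theorem}\label{Main}
Assume that $(M,\g)$ has bounded geometry and satisfies \eqref{D} with $T_0=1$. There are $a_0>0$ and $C$, depending only on $\delta$, such that the following hold.

(a) (Global regularity) If $0\le a<a_0$ and $\phi\in H^2(M)$, then \eqref{NLS} has a unique global solution $u\in C(\R:H^2)$.

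(b) (The critical case) If $a=0$ and $\phi\in H^1(M)$, then \eqref{NLS} has a unique global solution $u\in C(\R:H^1)\cap L^4_{loc}(\R:L^\infty)$, and it depends continuously on $\phi$. If $\phi\in H^2$, then
\begin{equation}\label{expbound}
\|u\|_{L^\infty(M\times[0,1])}\le \exp\big[(C_M+\|\phi\|_{H^1})^C\big]\,(1+\|\phi\|_{H^2})^{1/2}.
\end{equation}

(c) (Scattering) If $M=\H^3$, the solutions in (a) are bounded on $\H^3\times\R$, and there are $u_\pm\in H^2$ with
\[
\lim_{t\to\pm\infty}\|u(t)-e^{it\Delta_\g}u_\pm\|_{H^2}=0 .
\]
The solutions in (b) scatter in $H^1$.
\end{theorem}

The case $a=0$, $M=\H^3$ gives a new proof of the global existence and scattering results of \cite{IPS}. On $\H^3$ the kernel of $e^{it\Delta_\g}$ has modulus $(4\pi|t|)^{-3/2}d/\sinh d$, where $d$ is the distance, so \eqref{D} holds with $T_0=\infty$. The hypothesis also holds on $\H^2\times\R$ (see \cite{AP}), and on every convex cocompact hyperbolic three-manifold with critical exponent less than $1$ (see \cite{BGH}). Manifolds of the last class can contain infinitely many closed geodesics.

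The closest supercritical results that we know of are Euclidean. Tao \cite{T2} treated the wave equation with nonlinearity $u^5\log(2+u^2)$ for radial data; see also \cite{BD,CH}. For the Schr\"odinger equation, Roy \cite{R1,R2} treated radial data and a small power of $\log\log|u|$. Theorem \ref{Main} allows a power of $\log|u|$, general data and variable metrics. In the opposite direction, blow-up occurs for certain supercritical powers in higher dimensions \cite{MRRS}, and for supercritical defocusing systems \cite{T3}. Our exponent $a_0$ is small and we have not optimized it. We do not reach supercritical powers, nor closed manifolds, on which \eqref{D} fails.

The proof has three parts.

\begin{enumerate}
\item On \emph{any} manifold of bounded geometry, a solution can concentrate at frequency $L\tau^{-1/2}$ only during a fraction $L^{-1/4}$ of a short time interval of length $\tau$, up to powers of the energy (Proposition \ref{local}). This is where the defocusing sign is used.

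\item By \eqref{D}, each concentration at high frequency is preceded by another one at a comparable frequency. Following such a chain backward and using (1), we find energy at many different scales at a single time. The number of scales is therefore polynomial in the energy.

\item The highest concentration frequency is thus at most a single exponential of the energy, and the same is true of $\|u\|_{L^\infty}$. A single exponential can absorb a small power of a logarithm.
\end{enumerate}

Part (1) is inspired by Serre's compensated integrability \cite{S1,S2}. Serre uses the Monge--Amp\`ere equation to bound $\iint p\rho^{1/3}$ for a gas with density $\rho$ and pressure $p$. Here the stress tensor is not positive, and mass is not conserved after localization in space and frequency. We deal with the first problem by a third-order computation of Calabi's type, as used for optimal maps by Kolesnikov \cite{K}. We deal with the second by adding auxiliary Gaussian waves that carry the missing mass. The counting of scales in (2) goes back to the radial arguments of Bourgain \cite{B} and Tao \cite{T1}. The backward chain is modelled on Tao's work on the Navier--Stokes equations \cite{T4}.

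Section \ref{prelim} fixes notation and collects a few lemmas. In Section \ref{mainproof} we deduce Theorem \ref{Main} from the a priori estimate in Proposition \ref{key}. Section \ref{transport} contains the Morawetz inequality, which we transfer to $M$ in Section \ref{eucl}. Proposition \ref{key} is proved in Section \ref{proofkey}.

\section{Preliminaries}\label{prelim}

\subsection{Notation}
We write $\Delta=\Delta_\g$ and $\|\cdot\|_q=\|\cdot\|_{L^q}$. Implicit constants may depend on $M$ and on the constants in \eqref{D}. Exponents denoted by $C$ depend only on $\delta$. The parameter $K$ is larger than a constant $K_0(M)$, so that implicit constants can be absorbed in powers of $K$. We set
\[
\eta=K^{-10/\delta},\qquad b=K/\eta .
\]

Let $P_{\le N}=e^{\Delta/N^2}$. Let $P_N=P_{\le N}-P_{\le N/2}$ for $N\ge 2$, and $P_1=P_{\le1}$. Define $\widetilde P_N$ by $P_N=e^{\Delta/(4N^2)}\widetilde P_N$. Sums over $N$ run over $1,2,4,\dots$. For a function $u(x,t)$ we put
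\[
c_N(t)=N^{-1/2}\|P_Nu(t)\|_\infty .
\]

For bounded times, the heat kernel and its derivatives satisfy the usual Gaussian bounds \cite{CLY}. These give Bernstein's inequalities for the operators above and their derivatives. They also give, for $1\le q\le\infty$ and $N\ge2$,
\begin{equation}\label{poinc}
\|(1-P_{\le N/2})f\|_q+\|\widetilde P_Nf\|_q\lesssim N^{-1}\|\nabla f\|_q .
\end{equation}
All these bounds hold uniformly for the rescaled metrics $\tau^{-1}\g$, $\tau\le1$. By the spectral theorem, $\sum_N N^2\|\widetilde P_Nf\|_2^2\lesssim\|f\|_{H^1}^2$. We also use $\|f\|_6\lesssim\|f\|_{H^1}$ and $\|\nabla f\|_4^2\lesssim\|f\|_\infty\|f\|_{H^2}$.

Bernstein's inequality and \eqref{D} show that
\begin{equation}\label{kernel}
\|e^{(it+N^{-2})\Delta}\|_{L^1\to L^\infty}\lesssim N^3,\qquad \int_{-T_0}^{T_0}\|e^{(it+N^{-2})\Delta}\|_{L^1\to L^\infty}\,dt\lesssim N .
\end{equation}

\subsection{Nonlinearities and conservation laws}
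Let $\mathcal F_K$ be the class of smooth maps $F(z)=\gamma(|z|)|z|^4z$ such that $\gamma$ is nondecreasing and
\[
K^{-1}\le\gamma\le1,\qquad |F'(z)|\le C_1|z|^4,\qquad |F''(z)|\le C_1|z|^3 .
\]
Here $C_1$ is a large absolute constant, and the derivatives are real derivatives. Let $G(z)=\int_0^{|z|}\gamma(s)s^5\,ds$. Since $\gamma$ is nondecreasing,
\begin{equation}\label{pressure}
p_0(z):=\Re(\bar zF(z))-2G(z)\ge \tfrac23K^{-1}|z|^6 .
\end{equation}

If $(i\partial_t+\Delta)w=\mathcal N$, the densities
\[
\rho=|w|^2,\qquad j=\Im(\bar w\nabla w),\qquad Q=\Re(\nabla\bar w\otimes\nabla w)
\]
satisfy
\begin{equation}\label{laws}
\begin{split}
&\partial_t\rho+2\dv j=2\Im(\bar w\mathcal N),\\
&\partial_tj+2\dv Q-\tfrac12\nabla\Delta\rho=\Re(\overline{\mathcal N}\nabla w-\bar w\nabla\mathcal N).
\end{split}
\end{equation}
When $\mathcal N=F(w)$, the right-hand sides are $0$ and $-\nabla p_0(w)$.

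Since $H^2$ is an algebra, \eqref{NLS} is locally well-posed in $H^2$. By Gronwall's inequality, the $H^2$ norm stays finite as long as $u$ stays bounded.

\subsection{Some lemmas}

\begin{lemma}\label{basic}
(i) If $F\in\mathcal F_K$ and $N\ge2$, then
\[
\|\widetilde P_NF(f)\|_1\lesssim N^{-1/2}\|f\|_6^4\|f\|_{H^1}.
\]

(ii) If $\|f\|_6\lesssim K^{1/2}$, $N\ge b$ and $|P_Nf(x)|\ge\eta N^{1/2}/4$, then
\[
\int_{B(x,b/N)}|f|^2\ge K^{-C}N^{-2},\qquad \int_{B(x,b/N)}|f|^6\ge K^{-C}.
\]

(iii) Summing over dyadic $r\le 1$,
\[
\sum_r r^{-2}\sup_{x}\|f\|_{L^2(B(x,r))}^2\lesssim\|f\|_{H^1}^2 .
\]
\end{lemma}

\begin{proof}
(i) Let $v=P_{\le N}f$. We have $\|F(f)-F(v)\|_1\lesssim\|f\|_6^4\|f-v\|_3$ and $\|f-v\|_3\lesssim N^{-1/2}\|f\|_{H^1}$. By \eqref{poinc},
\[
\|\widetilde P_NF(v)\|_1\lesssim N^{-1}\|v\|_8^4\|\nabla v\|_2,
\]
and $\|v\|_8\lesssim N^{1/8}\|f\|_6$.

(ii) The complement of the ball contributes $O(b^{-1}N^{1/2}\|f\|_6)\ll\eta N^{1/2}$ to $P_Nf(x)$. Hence the integral of $|f|$ over the ball is $\gtrsim\eta N^{-5/2}$, and we apply H\"older's inequality.

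(iii) By Bernstein's inequality,
\[
r^{-1}\|P_Nf\|_{L^2(B(x,r))}\lesssim\min\big((Nr)^{-1},(Nr)^{1/2}\big)\,N\|\widetilde P_Nf\|_2 .
\]
The claim follows from Schur's test.
\end{proof}

For an interval $J$ we define
\[
Z(J)=\|u\|_{L^4(J:L^\infty)},\qquad S(J)^2=\sum_NN\|P_Nu\|^2_{L^2(J:L^\infty)} .
\]

\begin{lemma}\label{strich}
If $|J|\le T_0$, $t_0\in J$ and $(i\partial_t+\Delta)u=\mathcal N$, then
\[
\|u\|_{L^\infty(J:H^1)}+S(J)+Z(J)\lesssim\|u(t_0)\|_{H^1}+\|\mathcal N\|_{L^1(J:H^1)} .
\]
Moreover, for every dyadic $N_*$,
\begin{equation}\label{refined}
\|(1-P_{\le N_*})u\|_{L^4(J:L^\infty)}^4\lesssim S(J)^2\sup_{N>N_*,\,t\in J}c_N(t)^2 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{kernel} and a $TT^*$ argument,
\[
\|P_Ne^{it\Delta}f\|_{L^2(J:L^\infty)}\lesssim N^{1/2}\|\widetilde P_Nf\|_2 .
\]
Minkowski's inequality then gives the bound on $S$. If $0\le a_N\le cN^{1/2}$, then
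\[
\Big(\sum_Na_N\Big)^4\lesssim c^2\sum_{N\le N'}Na_Na_{N'}\lesssim c^2\sum_NNa_N^2 .
\]
This gives \eqref{refined}. Since $c_N(t)\lesssim\|u(t)\|_{H^1}$, it also gives the bound on $Z$.
\end{proof}

\section{Proof of the main theorem}\label{mainproof}

The theorem follows from an a priori bound on the frequencies at which a solution can concentrate.

\begin{proposition}\label{key}
Assume \eqref{D}, and let $F\in\mathcal F_K$ and $T\le T_0$, $T<\infty$. Let $u\in C([0,T]:H^2)$ satisfy
\begin{equation}\label{eqF}
(i\partial_t+\Delta)u=F(u),\qquad \sup_t\|u(t)\|_{H^1}^2\le K .
\end{equation}
Let $N_\flat\ge1$ be such that
\begin{equation}\label{data}
\|P_Ne^{it\Delta}u(0)\|_\infty\le\eta N^{1/2}/4\qquad\text{for all }N\ge N_\flat\text{ and all }t .
\end{equation}
Then there is a dyadic $N_*\in[N_\flat,\exp(K^C)N_\flat]$, depending only on $K$ and $N_\flat$, such that
\[
c_N(t)<\eta\qquad\text{for all }N>N_*\text{ and }t\in[0,T].
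\]
\end{proposition}

\begin{corollary}\label{sup}
Every solution as in Proposition \ref{key} satisfies
\[
\|u\|_{L^\infty(M\times[0,T])}\le\exp(K^C)(1+\|u(0)\|_{H^2})^{1/2}.
\]
\end{corollary}

\begin{proof}
We have $\|P_Ne^{it\Delta}u(0)\|_\infty\lesssim N^{-1/2}\|u(0)\|_{H^2}$. So we may take $N_\flat=K^C(1+\|u(0)\|_{H^2})$. Let $B=\|u\|_{L^\infty_{x,t}}$. Then
\[
\|\nabla F(u)\|_2\lesssim K^{1/2}B^4,\qquad \|\nabla F(u)\|_1\lesssim\|u\|_8^4\|\nabla u\|_2\lesssim K^2B .
\]
Suppose that $N\ge2$ and $X:=N/B^2\ge1$, and split the Duhamel integral at $t-s=XN^{-2}$. On the recent part we use the first bound, \eqref{poinc} and Bernstein's inequality. On the distant part we use the second bound, \eqref{poinc} and \eqref{D}. This gives
\[
\|P_Nu(t)\|_\infty\lesssim N^{-1/2}\|u(0)\|_{H^2}+K^{1/2}BX^{-1/2}+K^2BX^{-\delta}.
\]
We use this estimate for $N>\max(N_*,B^2/\eta)$. For $N_*<N\le B^2/\eta$ we use Proposition \ref{key}, and for $N\le N_*$ we use Bernstein's inequality. Summing,
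\[
B\lesssim (KN_*)^{1/2}+\eta^{1/2}B+K^2\eta^\delta B .
\]
The last two terms can be absorbed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
By time reversal we need only consider $t\ge0$.

(a) We may assume $a\le1$. Let $u$ be an $H^2$ solution on $[0,T]$, $T\le T_0$. By conservation of mass and energy, $\|u(t)\|_{H^1}^2\le E$, where $E$ depends only on $\phi$. Let
\[
B=\max(1,\|u\|_{L^\infty(M\times[0,T])}),\qquad \gamma_*=\log^a(2+4B^2).
\]
Choose a smooth nondecreasing $\chi$ with $\chi(s)=s$ on $[0,B]$, $\chi\le 2B$, and $s\chi'+s^2|\chi''|\lesssim\chi$. Then $\gamma_*^{1/4}u$ satisfies \eqref{eqF} with
\[
\gamma(s)=\gamma_*^{-1}\log^a\big(2+\chi(\gamma_*^{-1/4}s)^2\big),\qquad K=K_0+2\gamma_*(1+E),
\]
and $F\in\mathcal F_K$. Corollary \ref{sup} gives
\[
\log B\lesssim \log(2+\|\phi\|_{H^2})+(1+E)^C(1+\log B)^{aC}.
\]
Set $a_0=1/C$. If $a<a_0$, this bounds $B$ in terms of $\phi$, independently of $T$. Hence $u$ extends in $H^2$ to $[0,1]$, and we iterate.

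(b) The bound \eqref{expbound} is Corollary \ref{sup} with $\gamma\equiv1$. Next, let $u$ be as in Proposition \ref{key} and let $J\subset[0,T]$. We have $\|F(u)\|_{L^1(J:H^1)}\lesssim K^{1/2}Z(J)^4$. So Lemma \ref{strich} gives $S(J)\lesssim K^{1/2}(1+Z(J)^4)$ and
\begin{equation}\label{Zboot}
Z(J)^4\lesssim \|P_{\le N_*}u\|_{L^4(J:L^\infty)}^4+K\eta^2(1+Z(J)^4)^2 .
\end{equation}
The first term on the right is $O(K^2N_*^2|J|)$, and $K\eta^2$ is small. By continuity, $Z(J)\le1$ whenever $|J|\ll(KN_*)^{-2}$.

Given $\phi\in H^1$, let $u_k$ be the solution with data $P_{\le k}\phi\in H^2$. Since $N\|\widetilde P_N\phi\|_2\to0$, the same $K$ and $N_\flat$ work for all $k$. Hence the $u_k$ are bounded in $L^4([0,1]:L^\infty)$. If $u,u'$ both have $L^4(J:L^\infty)$ norm at most $\varepsilon$, then
\[
\|F(u)-F(u')\|_{L^1H^1}\lesssim\varepsilon^4\|u-u'\|_{L^\infty H^1}+\varepsilon^3K^{1/2}\|u-u'\|_{L^4L^\infty}.
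\]
Subdivide $[0,1]$ and apply Lemma \ref{strich} to differences. This shows that $u_k$ converges in $C([0,1]:H^1)\cap L^4([0,1]:L^\infty)$. The same estimate gives uniqueness and continuous dependence, and we iterate in time.

(c) On $\H^3$ we may take $T_0=\infty$, so the proof of (a) bounds $u$ on $\H^3\times[0,\infty)$. After the normalization used there, $u$ satisfies \eqref{eqF} on $[0,\infty)$, and one $N_*$ works for all times.

A Busemann function $\beta$ satisfies $|\nabla\beta|=1$, $\nabla^2\beta\ge0$ and $\Delta\beta=2$. Testing the momentum law in \eqref{laws} with $\nabla\beta$ and using \eqref{pressure}, we obtain the Morawetz inequality (cf.\ \cite{IS})
\[
\|u\|_{L^6(\H^3\times[0,\infty))}^6\lesssim K^2 .
\]
With $v=P_{\le N_*}u$ we have, on any interval $J$,
\[
\|v\|_{L^4L^\infty}^4\le\|v\|_{L^2L^\infty}\|v\|_{L^6L^\infty}^3\lesssim S(J)\,N_*^{3/2}\|u\|_{L^6(\H^3\times J)}^3 .
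\]
By \eqref{Zboot} and continuity, $Z(J)\le1$ on every interval on which the $L^6$ norm is small enough in terms of $K$ and $N_*$. Hence $Z([0,\infty))$ is bounded in terms of $K$ and $N_*$. For $a=0$ this bound passes to the $H^1$ solutions constructed in (b).

Finally, $\|F(u)\|_{H^s}\lesssim\|u\|_\infty^4\|u\|_{H^s}$ for $s=1,2$. Gronwall's inequality gives $F(u)\in L^1([0,\infty):H^s)$, and scattering follows.
\end{proof}

It remains to prove Proposition \ref{key}.

\section{A Morawetz inequality with a Monge--Amp\`ere weight}\label{transport}

In this section we work in $\R^3$. Let $\Gamma_r(x)=(2\pi r^2)^{-3/2}e^{-|x|^2/(2r^2)}$. A \emph{state} is a triple $(\rho,j,Q)$ on $\R^3\times\R$, with $\rho\ge0$ and $Q\ge0$ symmetric, such that
\begin{equation}\label{state}
\big|\tfrac12e\cdot\nabla\rho+i\,e\cdot j\big|^2\le\rho\, Q(e,e)\qquad\text{for all }e\in\R^3 .
\end{equation}
The densities of a complex-valued function form a state. By the Cauchy--Schwarz inequality, sums and positive superpositions of states are states.

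\begin{proposition}\label{MA}
There is an absolute constant $c_0>0$ with the following property. Let $0<r\le1/2$. Let $(\rho,j,Q)$ be a state with
\begin{equation}\label{Elaws}
\begin{split}
&\partial_t\rho+2\dv j=\sigma_1+\sigma_2,\\
&\partial_tj+\dv\big(2Q-\tfrac12\nabla^2\rho\big)+\nabla p=f .
\end{split}
\end{equation}
Assume that $\rho,j,Q,p,f,\sigma_1,\nabla\sigma_1,\sigma_2\in C_c(\R:L^1)$, and that
\[
|\sigma_2|\le \frac{c_0\,p}{\log(1/r)},\qquad \|\sigma_1\|_{L^1_tW^{1,1}_x}+\|\sigma_2\|_{L^1_{x,t}}+\|f\|_{L^1_{x,t}}\le m .
\]
Then
\[
\iint(\Gamma_r*p)(\Gamma_r*\rho)^{1/3}\,dx\,dt\lesssim m^{4/3}\log(1/r).
\]
\end{proposition}

\begin{proof}
{\bf Step 1: Gaussian carriers.} Let $\omega(t)>0$ be smooth and even. Consider the state
\[
\rho^\omega=\Gamma_{\omega(t)},\qquad j^\omega=\frac{\omega'}{2\omega}\,x\,\rho^\omega,\qquad
Q^\omega=\frac{\nabla\rho^\omega\otimes\nabla\rho^\omega}{4\rho^\omega}+\frac{j^\omega\otimes j^\omega}{\rho^\omega}.
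\]
Using $x\rho^\omega=-\omega^2\nabla\rho^\omega$, one checks that it satisfies \eqref{Elaws} with zero right-hand sides and with pressure $-\kappa\rho^\omega$, where
\[
\kappa=\tfrac12(\omega^{-2}-\omega\omega'').
\]
Moreover $j^\omega(0)=0$ and $\|j^\omega(t)\|_1\lesssim|\omega'(t)|$.

Let $\sigma=\sigma_+-\sigma_-$ be a bounded, continuous, integrable function of $t$ with values in $L^1$. The \emph{carrier of $\sigma$} is the state
\[
\iint\big[\sigma_-(y,s){\bf 1}_{s<t}+\sigma_+(y,s){\bf 1}_{s>t}\big]\,(\rho^\omega,j^\omega,Q^\omega)(x-y,t-s)\,dy\,ds .
\]
Its mass is at most $\|\sigma\|_{L^1_{x,t}}$. It satisfies \eqref{Elaws} with mass source $-\Gamma_{\omega(0)}*\sigma$ and no force. Its pressure is at least $-(|\kappa|\Gamma_\omega)*|\sigma|$, where the convolution is in space and time. We use two choices of $\omega$.

\emph{Free carriers of width $\varrho$.} Here $\omega^2=\varrho^2+t^2/\varrho^2$. Then $\kappa=0$ and $|\omega'|\le1/\varrho$.

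\emph{Slow carriers.} Here $\omega^2=(r^4+t^2)^{1/2}+t^2$, so $\omega\ge\omega(0)=r$. A direct computation gives $|\kappa|\lesssim\omega^{-2}$. The derivative $\omega'$ is bounded, and $|\omega'|\lesssim1$ for $|t|\ge1$. Also
\[
h:=\int_\R\omega^{-2}\,dt\lesssim\log(1/r).
\]

\medskip
{\bf Step 2: restoring conservation of mass.} With $\omega$ the slow width, let
\[
k(x,t)=\omega(t)^{-2}\,\Gamma_{\sqrt{\omega(t)^2-r^2}}(x).
\]
Then $\omega^{-2}\Gamma_\omega=\Gamma_r*k$ and $\|k\|_{L^1_{x,t}}=h$. Define a measure on spacetime by
\[
\mu=\sum_{n\ge0}(k/2h)^{*n}.
\]
It has total mass $2$, it dominates the Dirac mass at the origin, and $k*\mu\le2h\mu$.

Convolve \eqref{Elaws} with $\mu$ and with $\Gamma_r$. The mass source becomes $\Gamma_r*\mu*\sigma_1+\Gamma_r*\mu*\sigma_2$. We cancel the second term by adding the slow carrier of $\mu*\sigma_2$. If $c_0$ is small, the negative part of its pressure is at most a constant times
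\[
\Gamma_r*k*\mu*|\sigma_2|\le\frac{2hc_0}{\log(1/r)}\,\Gamma_r*\mu*p,
\]
and hence at most $\frac12\Gamma_r*\mu*p$.

For the first term, let $r_l=2^lr$ for $0\le l\le l_0$, where $r_{l_0}\in(1/2,1]$. With $\sigma=\mu*\sigma_1$ we write
\[
\Gamma_r*\sigma=\Gamma_{r_{l_0}}*\sigma+\sum_{l<l_0}\Gamma_{r_l}*\big(\sigma-\Gamma_{\sqrt3r_l}*\sigma\big).
\]
The function in parentheses has $L^1_{x,t}$ norm $O(r_lm)$. We cancel each term by a free carrier of width $r_l$. Each of these carriers has momentum $O(m)$ in $L^1_x$.

The sum of all these states satisfies \eqref{Elaws} with no mass source, with pressure at least $\frac12\Gamma_r*p$, and with a force of $L^1_{x,t}$ norm at most $2m$. Its density dominates $\Gamma_r*\rho$, and its total mass is $O(m)$. Its momentum in $L^1_x$ has upper limit $O(m\log(1/r))$ as $t\to\pm\infty$.

Periodize this state over the lattice $R\mathbb Z^3$, with $R$ large, and add the constant $m/R^3$ to the density. Call the resulting quantities $\bar\rho,\bar j,\bar Q,\bar p,\bar f$. The density $\bar\rho$ is positive, smooth in $x$ and $C^1$ in $t$. Its integral over the torus is a constant $\bar m\approx m$.

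\medskip
{\bf Step 3: the weight.} We use the following theorem of Y.\,Y. Li \cite{L}. If $A$ is a positive definite matrix, every smooth positive periodic function with mean $\det A$ equals $\det(A+\nabla^2\psi)$ for a unique smooth periodic $\psi$ of mean zero with $A+\nabla^2\psi>0$. Thus, for each $t$, there is a periodic $\psi$ with
\[
H:=R^{-1}I+\nabla^2\psi>0,\qquad \det H=\bar\rho/\bar m .
\]
By the implicit function theorem, $\psi$ is $C^1$ in $t$. Along each line in the direction $x_l$, the function $\partial_l\psi$ is $R$-periodic, has mean zero, and has derivative at least $-1/R$. Hence $|\partial_l\psi|\le1$.

Integrating over the torus, we have
\begin{equation}\label{virial}
\begin{split}
\frac d{dt}\int\nabla\psi\cdot\bar j={}&\int\nabla\psi_t\cdot\bar j+\int H:\big(2\bar Q-\tfrac12\nabla^2\bar\rho\big)+\int\bar p\operatorname{tr}H\\
&+\int\nabla\psi\cdot\bar f-\frac1R\int(2\operatorname{tr}\bar Q+3\bar p).
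\end{split}
\end{equation}
We claim that the first two integrals on the right have a nonnegative sum. By \eqref{state}, that sum is at least $I_1+I_2$, where
\[
I_1=\int\nabla\psi_t\cdot\bar j+2\int\frac{H(\bar j,\bar j)}{\bar\rho},\qquad I_2=-\frac12\int\bar\rho\,H:\nabla^2\log\bar\rho .
\]
We will use twice that the matrix $\bar\rho H^{-1}=\bar m\operatorname{cof}H$ is divergence-free.

Differentiating the Monge--Amp\`ere equation in time gives
\[
\dv(\bar\rho H^{-1}\nabla\psi_t)=\partial_t\bar\rho=-2\dv\bar j .
\]
Let $Y=-\int\nabla\psi_t\cdot\bar j$. Testing with $\psi_t$, we get $\int\bar\rho H^{-1}(\nabla\psi_t,\nabla\psi_t)=2Y$. By the Cauchy--Schwarz inequality,
\[
Y^2\le2Y\int\frac{H(\bar j,\bar j)}{\bar\rho},
\]
and therefore $I_1\ge0$.

Differentiating the equation twice in space gives
\[
\partial_k\partial_l\log\bar\rho=H^{\alpha\beta}\partial_\alpha\partial_\beta H_{kl}-\operatorname{tr}\big(H^{-1}\partial_kH\,H^{-1}\partial_lH\big),
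\]
where $(H^{\alpha\beta})=H^{-1}$. After one integration by parts,
\[
2I_2=\int\bar\rho\,H^{\alpha\beta}\partial_\alpha H_{kl}\,\partial_\beta H_{kl}+\int\bar\rho\,H_{kl}\operatorname{tr}\big(H^{-1}\partial_kH\,H^{-1}\partial_lH\big).
\]
The traces form a Gram matrix in $k,l$, so both integrands are nonnegative. This proves the claim.

By the arithmetic--geometric mean inequality, $\operatorname{tr}H\ge3(\bar\rho/\bar m)^{1/3}$. Integrate \eqref{virial} over $[-T,T]$. Let $R\to\infty$, which removes the last term, and then let $T\to\infty$. The proposition follows.
\end{proof}

\section{Euclidean approximations}\label{eucl}

We now transfer Proposition \ref{MA} to the manifold. Hypothesis \eqref{D} is not used in this section. For an interval $J$ and $0<\theta<1$, let $\theta J$ be the concentric interval of length $\theta|J|$.

\begin{proposition}\label{local}
Let $F\in\mathcal F_K$, and let $u\in C(J:H^2)$ satisfy \eqref{eqF} on an interval $J$ of length $\tau$. If $L:=N\tau^{1/2}\ge2$ and $\tau\le L^{-16}$, then
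\[
\big|\{t\in\tfrac12J:\ c_N(t)\ge\eta/2\}\big|\le K^CL^{-1/4}\tau .
\]
\end{proposition}

\begin{proof}
We may assume that $L$ exceeds a large power of $K$, since otherwise the claim is trivial. We write $X\lessapprox1$ for $X\lesssim(K\log L)^C$.

Replace $\g$ by $\tau^{-1}\g$, and $u(t)$ by $\tau^{1/4}u(\inf J+\tau t)$. This preserves the class $\mathcal F_K$ and the norms $\|\nabla u\|_2$ and $\|u\|_6$. It replaces $J$ by $[0,1]$ and $N$ by $L$.

\medskip
{\bf Step 1: the high-frequency part.} Let $v=e^\Delta u$ and $w=u-v$. Then
\[
\|v\|_6+\|v\|_\infty+\|\nabla v\|_2+\|\nabla v\|_\infty+\|w\|_{H^1}\lesssim K^{1/2}.
\]
We have $(i\partial_t+\Delta)w=\mathcal N_1+\mathcal N_2$, where
\[
\mathcal N_1=F(v+w)-F(v),\qquad \mathcal N_2=(1-e^\Delta)F(v)-e^\Delta\mathcal N_1 .
\]
These terms satisfy
\[
\begin{split}
&\|\mathcal N_1\|_1\lesssim\|w\|_5^5+\|v\|_8^4\|w\|_2\lessapprox1,\\
&\|\mathcal N_2\|_{H^1}\lesssim\|\nabla F(v)\|_2+\|\mathcal N_1\|_1\lessapprox1 .
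\end{split}
\]
So in \eqref{laws}, $\mathcal N_2$ contributes a mass source of size $\lessapprox1$ in $W^{1,1}$ and a force of size $\lessapprox1$ in $L^1$.

To treat $\mathcal N_1$, set
\[
\begin{split}
&W=G(v+w)-G(v)-\Re(\overline{F(v)}w),\\
&\tilde p=\Re(\bar w\mathcal N_1)-2W,\qquad \tilde\sigma=2\Im(\bar w\mathcal N_1).
\end{split}
\]
By the chain rule,
\[
\Re(\overline{\mathcal N_1}\nabla w-\bar w\nabla\mathcal N_1)=-\nabla\tilde p-2\Re\Big(\overline{\big(\mathcal N_1-F'(v)w\big)}\,\nabla v\Big).
\]
The last term is $O\big((|w|^5+|v|^3|w|^2)|\nabla v|\big)$, so it is $\lessapprox1$ in $L^1$. Taylor's formula and the identity $\Im(\bar wF(w))=0$ give
\[
|\tilde p-p_0(w)|+|\tilde\sigma|\lesssim|v||w|^5+|v|^4|w|^2 .
\]

Let $\lambda=K^2\log L$. By \eqref{pressure}, wherever $|w|\ge\lambda$ we have
\[
\tilde p\ge\frac{|w|^6}{2K},\qquad |\tilde\sigma|\le \frac{c_0\,\tilde p}{\log L}.
\]
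Choose a smooth function $0\le\vartheta\le1$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put
\[
p=\vartheta(|w|/\lambda)\,\tilde p,\qquad \sigma_2=\vartheta(|w|/\lambda)\,\tilde\sigma .
\]
The remainders $\tilde p-p$ and $\tilde\sigma-\sigma_2$ are $O(\lambda^4|w|^2)$, and their gradients are $O(\lambda^4|w||\nabla w|+\lambda^3|w|^2|\nabla v|)$. So they are $\lessapprox1$ in $W^{1,1}$.

Altogether, the densities of $w$ satisfy
\begin{equation}\label{Mlaws}
\begin{split}
&\partial_t\rho+2\dv j=\sigma_1+\sigma_2,\\
&\partial_tj+2\dv Q-\tfrac12\nabla\Delta\rho+\nabla p=f .
\end{split}
\end{equation}
Here $|\sigma_2|\le c_0p/\log L$ and, uniformly in $t$,
\[
\|\sigma_1\|_{W^{1,1}}+\|p\|_1+\|f\|_1\lessapprox1 .
\]

\medskip
{\bf Step 2: superposing the charts.} Let $\ell=\tau^{-1/4}$. The rescaled manifold has injectivity radius $\gtrsim\ell^2$. In normal coordinates on a ball of radius $\ell$, the functions $\g_{kl}-\delta_{kl}$ and their derivatives are $O(\ell^{-2})$.

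Choose a partition of unity $\sum_\alpha\chi_\alpha^2=1$ subordinate to such balls, with bounded overlap and $|\partial^n\chi_\alpha|\lesssim\ell^{-|n|}$. Using the coordinates, regard all the functions $\chi_\alpha w$ as functions on a single copy of $\R^3$. Choose $0\le\zeta\in C_c^\infty((0,1))$ equal to $1$ on $[1/4,3/4]$. Let $(\rho',j',Q')$ be $\zeta(t)$ times the sum over $\alpha$ of the Euclidean states of $\chi_\alpha w$.

Multiply \eqref{Mlaws} by $\zeta\chi_\alpha^2$, write the result in coordinates, and sum over $\alpha$. This gives the Euclidean laws \eqref{Elaws} for $(\rho',j',Q')$, with
\[
p'=\zeta\sum_\alpha\chi_\alpha^2p,\qquad \sigma_2'=\zeta\sum_\alpha\chi_\alpha^2\sigma_2 .
\]
The terms $\sigma_1'$ and $f'$ are defined in the same way, and also include the terms containing $\zeta'$. They are $\lessapprox1$ in $W^{1,1}$ and $L^1$ respectively.

Both laws contain an additional error of the form $\sum_{|n|\le3}\partial^nE_n$. Each $E_n$ is a sum of products of one of the densities
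\[
|w|^2,\qquad \bar w\,\partial_kw,\qquad \partial_k\bar w\,\partial_lw,\qquad p
\]
with a coefficient of size $O(\ell^{-1})$. The coefficient is small because it contains a derivative of $\chi_\alpha$, or the difference $\g_{kl}-\delta_{kl}$ or one of its derivatives. By bounded overlap, $\ell\|E_n\|_1\lessapprox1$.

Let $r=b/L$ and convolve everything with $\Gamma_r$. Since $r^{-4}\le L^4\le\ell$, the errors become $\lessapprox1$ in $W^{1,1}$, and we include them in $\sigma_1'$ and $f'$. Proposition \ref{MA} now applies with $m\lessapprox1$, and gives
\begin{equation}\label{MAapplied}
\iint(\Gamma_{\sqrt2r}*p')(\Gamma_{\sqrt2r}*\rho')^{1/3}\,dx\,dt\lessapprox1 .
\end{equation}

\medskip
{\bf Step 3: the cost of a concentration.} Suppose that $t\in[1/4,3/4]$ and $c_L(t)\ge\eta/2$. Since $\|v\|_\infty\lesssim K^{1/2}$, there is a point $x$ with $|P_Lw(x,t)|\ge\eta L^{1/2}/4$. By Lemma \ref{basic}(ii),
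\[
\int_{B(x,r)}|w|^2\ge K^{-C}L^{-2},\qquad \int_{B(x,r)}p\ge K^{-C}.
\]
For the second inequality, note that the set where $|w|\le2\lambda$ contributes only $O(\lambda^6r^3)$ to $\int_{B(x,r)}|w|^6$.

Some $\chi_\alpha$ is $\gtrsim1$ on this ball. Hence the spatial integral in \eqref{MAapplied} at time $t$ is at least
\[
K^{-C}r^{-1}L^{-2/3}\ge K^{-C}L^{1/3}.
\]
The set of such times therefore has measure $\lesssim(K\log L)^CL^{-1/3}$. Undoing the scaling proves the proposition.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{proofkey}

Let $\Lambda_1=(K^4/\eta)^{1/\delta}$, and let $\Lambda$ be a dyadic number with $\Lambda\approx(K^3\Lambda_1/\eta)^2$. Both are bounded by $K^C$. Enlarging $N_\flat$ by a factor $K^C$, we may assume that it exceeds each of the finitely many powers of $K$ that appear below.

\subsection{Backward propagation of concentration}

\begin{lemma}\label{back}
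Assume that $N\ge N_\flat$ and $c_N(t)\ge\eta$. Then there are $t'\in[0,t)$ and a dyadic $N'$ such that
\[
c_{N'}(t')\ge\eta,\qquad \Lambda^{-1}\le N'/N\le\Lambda,\qquad \Lambda^{-1}\le N^2(t-t')\le\Lambda .
\]
\end{lemma}

\begin{proof}
Suppose not. By \eqref{data} and the Duhamel formula,
\begin{equation}\label{duh}
\frac{3\eta}{4}\le N^{-1/2}\int_0^t\big\|e^{i(t-s)\Delta}P_NF(u(s))\big\|_\infty\,ds .
\end{equation}
By Lemma \ref{basic}(i), $\|\widetilde P_NF(u)\|_1\lesssim K^{5/2}N^{-1/2}$. So by \eqref{kernel} and \eqref{D}, the times with $N^2(t-s)\notin[\Lambda_1^{-1},\Lambda_1]$ contribute $O(K^{5/2}\Lambda_1^{-\delta})\ll\eta$ to the right-hand side.

At the remaining times write $u=u_{lo}+u_{mid}+u_{hi}$, where
\[
u_{lo}=P_{\le N/\Lambda}u,\qquad u_{hi}=(1-P_{\le\Lambda N})u .
\]
By assumption, each dyadic piece of $u_{mid}$ satisfies
\[
\|P_{N'}u\|_6\le\|P_{N'}u\|_2^{1/3}\|P_{N'}u\|_\infty^{2/3}\lesssim K^{1/6}\eta^{2/3}.
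\]
Lemma \ref{basic}(i) and \eqref{kernel} then show that $F(u_{mid})$ contributes
\[
O\big(K^{7/6}(\log\Lambda)^4\eta^{8/3}\big)\ll\eta .
\]
Next, by H\"older's inequality,
\[
\begin{split}
&\|F(u)-F(u_{lo}+u_{mid})\|_1\lesssim K^2\|u_{hi}\|_3\lesssim K^{5/2}(\Lambda N)^{-1/2},\\
&\|F(u_{lo}+u_{mid})-F(u_{mid})\|_{3/2}\lesssim K^2\|u_{lo}\|_\infty\lesssim K^{5/2}(N/\Lambda)^{1/2}.
\end{split}
\]
The operator $e^{it\Delta}P_N$ has norm $O(N^3)$ from $L^1$ to $L^\infty$, and norm $O(N^2)$ from $L^{3/2}$ to $L^\infty$. So these two terms contribute $O(K^{5/2}\Lambda_1\Lambda^{-1/2})\ll\eta$. This contradicts \eqref{duh}.
\end{proof}

Suppose that $c_{N_0}(t_0)\ge\eta$ for some $N_0\ge N_\flat$. To prove Proposition \ref{key} we must show that $N_0\le\exp(K^C)N_\flat$.

Apply Lemma \ref{back} repeatedly, as long as the frequency is at least $N_\flat$. We obtain times $t_0>t_1>\dots$ and frequencies $N_n$ with $c_{N_n}(t_n)\ge\eta$. The frequencies are bounded, because $u\in C([0,T]:H^2)$, and so the time steps are bounded below. Hence the process stops at an index $n_*$ with $N_{n_*}<N_\flat$.

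For $n<n_*$ let $I_n=(t_{n+1},t_n]$, and put $N(t)=N_n$ on $I_n$. We have
\begin{equation}\label{length}
\Lambda^{-1}N_n^{-2}\le|I_n|\le\Lambda N_n^{-2}.
\end{equation}
The equation and Bernstein's inequality give $\|\partial_tP_Nu\|_\infty\lesssim K^{5/2}N^{5/2}$. Hence $c_{N_n}\ge\eta/2$ on the last $\Lambda^{-1}N_n^{-2}$ units of time in $I_n$. This is a proportion at least $\Lambda^{-2}$ of $I_n$.

Let $J\subset(t_{n_*},t_0]$ have length $\tau$. Suppose that $L=N\tau^{1/2}\ge\Lambda$ and $\tau\le L^{-16}$. Any $I_n$ with $N_n=N$ that meets $\frac13J$ is contained in $\frac12J$. So Proposition \ref{local} gives
\begin{equation}\label{count}
\sum_{n:\ N_n=N,\ I_n\cap\frac13J\ne\emptyset}|I_n|\le K^CL^{-1/4}\tau .
\end{equation}

\subsection{Every interval contains a long step}
The bound \eqref{count} is available only for $L\le\tau^{-1/16}$, because of the curvature. An induction on the length of the interval makes up for this restriction.

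\begin{lemma}\label{porous}
There is $A=K^C$ such that every interval $J\subset(t_{n_*},t_0]$ of length $\tau\le A^{-200}$ contains a time $t$ with $N(t)\le A\tau^{-1/2}$.
\end{lemma}

\begin{proof}
Take $A\ge2\Lambda$. Since $N(t)$ is bounded, the claim holds for all sufficiently short intervals. If it fails, we can therefore choose a counterexample $J$, of length $\tau$, such that it holds for all intervals of length at most $\tau/2$. Then $N(t)>A\tau^{-1/2}$ on $J$.

Divide $\frac13J$ into $\nu=\lfloor A^{20}/3\rfloor$ equal pieces. Their length $\tau'$ lies between $A^{-20}\tau$ and $2A^{-20}\tau$. The claim holds for each piece, so each piece meets some $I_n$ with
\[
A<L_n:=N_n\tau^{1/2}\le A^{11}.
\]
For these frequencies $\tau\le L_n^{-16}$, so \eqref{count} applies. We distinguish two ranges.

If $L_n\le A^9$, then $|I_n|\ge\tau'$ by \eqref{length}. So $I_n$ meets $O(|I_n|/\tau')$ pieces. By \eqref{count}, such intervals have total length $O(K^CA^{-1/4}\tau)$.

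If $A^9<L_n\le A^{11}$, then $|I_n|\gtrsim\tau'/(\Lambda A^2)$. So $I_n$ meets $O(\Lambda A^2|I_n|/\tau')$ pieces. By \eqref{count}, such intervals have total length $O(K^CA^{-9/4}\tau)$.

Counting the pieces gives $\nu\lesssim K^C\Lambda A^{-1/4}\nu$. This is impossible if $A$ is a sufficiently large power of $K$.
\end{proof}

\subsection{Counting the scales}
Let $R$ be dyadic with $N_\flat\le R<N_0$, and let $n\ge1$ be the first index with $N_n\le R$. Then $N_n>R/\Lambda$, and $N(t)>R$ on $(t_n,t_0]$. Since $A^2R^{-2}\le A^{-200}$, Lemma \ref{porous} implies that
\[
t_0-t_n\le A^2R^{-2}.
\]
By Lemma \ref{basic}(ii), there is a point $x$ with
\[
\|u(t_n)\|_{L^2(B(x,b\Lambda/R))}\ge K^{-C}R^{-1}.
\]

Let $\varrho=D/R$, where $D\ge b\Lambda$ is dyadic. Let $\chi$ be a cutoff equal to $1$ on $B(x,\varrho)$, supported in $B(x,2\varrho)$, with $|\nabla\chi|\le\varrho^{-1}$. The mass law in \eqref{laws} gives
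\[
\Big|\frac d{dt}\|\chi u\|_2\Big|\le2K^{1/2}\varrho^{-1}.
\]
Between the times $t_n$ and $t_0$, the norm $\|\chi u\|_2$ therefore changes by at most $2K^{1/2}A^2D^{-1}R^{-1}$. Choose $D$ comparable to a large power of $K$, independent of $R$. Then $2\varrho\le1$, by our assumption on $N_\flat$, and
\[
\|u(t_0)\|_{L^2(B(x,2\varrho))}\ge K^{-C}\varrho .
\]

Different values of $R$ give different dyadic radii $\varrho$, and all these lower bounds hold at the same time $t_0$. By Lemma \ref{basic}(iii), there are at most $K^C$ such values of $R$. Thus $\log(N_0/N_\flat)\le K^C$, which completes the proof of Proposition \ref{key}. \qed

\end{document}
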